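\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{n-1}}
\newcommand{\E}{\mathcal E}
\newcommand{\U}{\mathcal U}
\newcommand{\Ha}{\mathcal H}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Div}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\title[Non-spherical clusters of $n+3$ equal bubbles]{Isoperimetric clusters of $n+3$ equal bubbles are not spherical in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every large $n$, a least-perimeter cluster of $n+3$ equal volumes in $\R^n$ has an interface which lies on no sphere and no hyperplane. Minimizers with at most $n+1$ bubbles are known to be spherical, so this locates the failure of sphericity to within one bubble. The proof combines an improved convergence theorem, whose small parameter is the inverse of the dimension, with an expansion of the perimeter to exponential accuracy.
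\end{abstract}

\maketitle

\section{Introduction}
The multi-bubble theorem, conjectured by Sullivan \cite{SM96} and recently proved by Wang \cite{Wan26}, states that $N\le n+1$ given volumes in $\R^n$ are enclosed and separated with least area only by a {\it standard cluster}, a configuration built entirely from pieces of spheres and hyperplanes. This paper is concerned with larger values of $N$. We use the language of sets of finite perimeter. An {\it $N$-cluster} $\E$ consists of disjoint {\it chambers} $\E(1),\dots,\E(N)\subset\R^n$, each with finite perimeter and with finite positive volume, and $\E(0)$ denotes the complement of their union. We set
\[
P(\E)=\frac12\sum_{h=0}^NP(\E(h))\,,\qquad \vol(\E)=(|\E(1)|,\dots,|\E(N)|)\,.
\]
Almgren \cite{Alm76} proved that for every $m\in(0,\infty)^N$ the infimum
\begin{equation}\label{problem}
I(m)=\inf\big\{P(\E):\vol(\E)=m\big\}
\end{equation}
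is attained. The minimizers are called {\it isoperimetric clusters}. Up to a closed $\Ha^{n-1}$-negligible set, the boundary of an isoperimetric cluster is a smooth hypersurface, whose connected components we call {\it faces}. The cluster is {\it spherical} if each face lies on a sphere or on a hyperplane.

Faces have constant mean curvature, so all planar isoperimetric clusters are spherical. For $n\ge3$ one expects sphericity to fail shortly after the range of the multi-bubble theorem. The evidence is a computer simulation by Sullivan of a cluster of six bubbles in $\R^3$ with a saddle-shaped face; see \cite{Sul99,Sul14} and \cite[Section 3]{Mil25}. To our knowledge the literature contains no proof, in any dimension, that a global minimizer in \eqref{problem} can be non-spherical. Our first result shows that in high dimension this happens with $n+3$ bubbles, the number suggested by Sullivan's example, and with the simplest choice of volumes.

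\begin{theorem}[Equal volumes]\label{thm main}
There exists $n_0$ such that, if $n\ge n_0$, then no isoperimetric cluster in $\R^n$ with $n+3$ chambers of equal volume is spherical. The same holds with $n+4$, $n+5$, $n+6$, or $n+7$ chambers.
\end{theorem}

\begin{remark}
Together with the multi-bubble theorem, this shows that for $n\ge n_0$ the least number of chambers of a non-spherical isoperimetric cluster is either $n+2$ or $n+3$. We do not decide the case $N=n+2$, and our method gives no information on six bubbles in $\R^3$. The proof of Theorem \ref{thm main} is quantitative, but we have not computed $n_0$.
\end{remark}

The phenomenon survives small changes of the volumes and the addition of any number of small bubbles.

\begin{theorem}[Any larger number of bubbles]\label{thm open}
If $n\ge n_0$ and $N\ge n+3$, then there is a non-empty open set of vectors $m\in(0,\infty)^N$ for which no minimizer in \eqref{problem} is spherical.
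\end{theorem}

Let us describe earlier work and the method of proof. Problem \eqref{problem} was solved for two bubbles in \cite{FAB93,HMRR02,Rei08}, and for three planar bubbles in \cite{Wic04}. Milman and Neeman \cite{MN25} proved that isoperimetric clusters are spherical whenever $N\le n$, and used this to identify them for $N\le\min\{4,n\}$. The full range $N\le n+1$ is covered by \cite{Wan26}; the case $N=n+1$ is also treated in \cite{Crit26a,Crit26b}. None of these results is needed in our proofs.

Our argument resembles in outline the scheme by which Cicalese, Leonardi, and Maggi \cite{CLM17} obtained the sharp stability inequality for planar double bubbles. One first shows that a suitable minimizer is close in volume to a model. An {\it improved convergence theorem} then turns this into precise information on the faces and on the position of the singular set. Finally one expands the perimeter, converting the volume constraints into perimeter by an identity involving the pressures. In our problem the model is a union of almost disjoint unit balls, and the small parameter is $1/n$. The improved convergence theorem of \cite{CLM16}, which is the one used in \cite{CLM17}, is planar. We prove a loose analogue, valid for spherical clusters in high dimension. It rests on the fact that a spherical cluster carries a semiconvex, piecewise quadratic potential. This is a local form of the Voronoi representations found in \cite{Mou97,Epp14} for planar foams and in \cite{MN25} for $N\le n$.

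The outcome can be summarized as follows. Two unit balls whose centers are at distance one form a standard double bubble. In high dimension this saves an exponentially small amount $\gamma$ of perimeter, whose asymptotic value also appears in \cite{Zha26}. Triple overlaps are exponentially smaller than $\gamma$. We show that a spherical minimizer saves at most $\gamma$ for each pair of centers at distance one, up to a total error $o(\gamma)$. Its perimeter is thus controlled by a contact number, as in the theory of finite sphere packings \cite{Bez12}. Now the dihedral angle of the regular $n$-simplex is $\arccos(1/n)$, so four simplices arranged around a common $(n-2)$-dimensional face leave a gap of about $4/n$. Closing the gap produces $n+3$ points with one more pair of neighbors than exact contacts allow. A spherical minimizer cannot do this, because the 120 degree law fixes the distance between neighboring centers. A competitor can, at a cost of about $\gamma/20$.

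In section \ref{section reduction} we show that a spherical minimizer is close to a union of almost disjoint balls. In section \ref{section proofs} we derive Theorems \ref{thm main} and \ref{thm open} from a lower bound on its perimeter, which is then established in section \ref{section lower}. Appendix \ref{appendix} contains the compactness result needed for Theorem \ref{thm open}.

\section{Reduction to almost disjoint balls}\label{section reduction}

\subsection{Isoperimetric clusters, pressures, and spherical caps}
We use the following regularity properties of an isoperimetric cluster $\E$, see \cite{Alm76,Tay76,Sim93,CES22} and the accounts in \cite[Part IV]{Mag12} and \cite[Section 2]{MN25}. The sets $\E(h)$ can be taken open, and bounded for $h\ge1$. The union $\pa\E$ of their boundaries splits into three parts.

\smallskip

\noindent (a) Near a point of the {\it regular part} $\pa^*\E$, exactly two of the sets $\E(h)$ are present, and they are separated by a smooth hypersurface.

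\noindent (b) Near a {\it triple point}, exactly three of them are present. They are separated by three $C^{1,\alpha}$-hypersurfaces with boundary, which meet at 120 degrees along an $(n-2)$-dimensional manifold.

\noindent (c) The remaining set $Z$ is compact, and $\Ha^{n-2}(Z)=0$.

\smallskip

\noindent In particular $\Sigma=\pa\E\setminus\pa^*\E$ is closed and $\Ha^{n-1}$-negligible. There are {\it pressures} $p_0=0,p_1,\dots,p_N$ such that
\begin{equation}\label{first variation}
\int_{\pa^*\E}\Div_{\pa^*\E}X\,d\Ha^{n-1}=(n-1)\sum_{h=1}^Np_h\int_{\E(h)}\Div X
\end{equation}
for every smooth vector field $X$. A face between $\E(h)$ and $\E(k)$ has mean curvature $(n-1)(p_h-p_k)$ with respect to the outer normal of $\E(h)$. The connected components of $\R^n\setminus\pa\E$ are called {\it cells}. We do not assume that the chambers, or $\E(0)$, are connected.

Except in the appendix, $n$ is large, $N\le2n$, and $c$, $C$ denote positive absolute constants which may change from line to line. We write $\om=\om_n$ for the volume of the unit ball $B$, and $\sigma$ for the uniform probability measure on $\Sp$. For $t\ge0$ we set
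\[
A(t)=\om_{n-1}(1-t^2)_+^{(n-1)/2}\,,\qquad V(t)=\int_t^\infty A\,,\qquad \kappa(t)=\sigma(\{\theta:\theta_1\ge t\})\,.
\]
Thus $V(t)$ is the volume of a cap of $B$ {\it at level $t$}, and $A(t)$ is the area of its base. The divergence theorem gives $n\om\,\kappa(t)=nV(t)+tA(t)$. For each fixed $t\in(0,1)$,
\begin{equation}\label{caps}
\frac{A(t)}\om\,,\quad\frac{V(t)}\om\,,\quad\kappa(t)\qquad\mbox{are all of the form}\qquad(1-t^2)^{n/2}e^{o(n)}\,.
\end{equation}
Our unit of perimeter is
\[
\gamma=2\,V(1/2)=(3/4)^{n/2}e^{o(n)}\,\om\,.
\]
The logarithmic derivative of $A$ is $-(n-1)t/(1-t^2)$. Hence, locally uniformly in $s\in\R$,
\begin{equation}\label{fine caps}
\begin{split}
2V\Big(\frac12+\frac sn\Big)&=(1+o(1))\,e^{-2s/3}\,\gamma\,,\\
A\Big(\frac12+\frac sn\Big)&=(1+o(1))\,\frac n3\,e^{-2s/3}\,\gamma\,.
\end{split}
\end{equation}
Finally, fix $\beta>0$ and let $\U$ be a set of at most $n^C$ unit vectors. If $L\subset\R^n$ is a subspace of dimension at most four, then by applying \eqref{caps} in $L^\perp$ we find
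\begin{equation}\label{free direction}
\xi\in\Sp\cap L^\perp\qquad\mbox{such that}\qquad|\xi\cdot u|<\beta\quad\forall u\in\U\,.
\end{equation}

\subsection{Two a priori estimates}
In the rest of this section $\E$ is an isoperimetric cluster with $N$ chambers of volume $\om$. Taking $X(x)=x$ in \eqref{first variation}, and comparing $\E$ with $N$ disjoint unit balls, we get
\begin{equation}\label{virial}
P(\E)=n\om\sum_{h=1}^Np_h\le Nn\om\,.
\end{equation}
The equality extends the formula $P=2(m_1/r_1+m_2/r_2)$ used in \cite{CLM17}. We set
\[
\bar p=\max_hp_h\,,\qquad\rho=1/\bar p\,.
\]

\begin{lemma}\label{lemma pressure}
We have $|\bar p-1|\le C\,n^{-1}\log n$. In particular $\rho=1+o(1)$ and $\rho^n\ge n^{-C}$.
\end{lemma}

\begin{proof}
The isoperimetric inequality for the union of the chambers and \eqref{virial} give $\bar p\ge N^{-1/n}$. For the upper bound we deflate one chamber, and restore its volume by adding a ball.

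Let $H_t$ be the heat semigroup and let $s=n^{-9}$. Then
\[
\|H_s1_{\E(k)}-1_{\E(k)}\|_{L^1}\le\sqrt{2ns}\,P(\E(k))\le3n^{-2}\om\,.
\]
So the matrix with entries $\om^{-1}\int_{\E(l)}H_s1_{\E(k)}$, $1\le k,l\le N$, is within $3n^{-2}$ of the identity as an operator on $\ell^1$. Given $h\ge1$, we can therefore find $g=\sum_{k=1}^Nb_k1_{\E(k)}$ with $\sum_k|b_k|\le2$ and $\int_{\E(k)}H_sg=\om\,\delta_{hk}$ for $k\ge1$. The smooth field $X=-\int_s^\infty\nabla H_tg\,dt$ satisfies $\Div X=H_sg$. In the operator norm,
\[
|\nabla^2H_tg|\le C\,t^{-1}\|H_{t/2}g\|_{L^\infty}\le C\min\{t^{-1},t^{-2}\}\,,
\]
and thus $|\nabla X|\le C\log n\le n$.

Let now $t=n^{-8}$. The Jacobian and the tangential Jacobians of the diffeomorphism $\Id-tX$ differ from their linearizations by at most $Cn^4t^2=Cn^{-4}t$. By \eqref{first variation}, the image of $\E$ has perimeter at most
\[
P(\E)-(n-1)\,p_h\,\om\,t+Cn^{-2}\om\,t\,,
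\]
and its $k$-th volume is $\om(1-t\,\delta_{hk}+O(n^{-4}t))$. After a slight contraction, which lowers the perimeter, the $k$-th volume lies between $\om-\om\,t(\delta_{hk}+Cn^{-4})$ and $\om$. We add the missing volumes as distant disjoint balls. A ball of volume $\om v$ has perimeter $n\om\,v^{1-1/n}$, so this costs at most $n\om\,t\,n^{12/n}(1+Cn^{-3})$. By minimality, $(n-1)p_h\le n^{1+12/n}+C$.
\end{proof}

\begin{lemma}\label{lemma convex}
If $\E$ is spherical and $\Omega$ is a cell contained in $\E(h)$, $0\le h\le N$, then its outer unit normal satisfies
\begin{equation}\label{almost convex}
\nu_\Omega(z)\cdot(x-z)\le\frac{\bar p-p_h}2\,|x-z|^2\,,\qquad\forall z\in\pa\Omega\cap\pa^*\E\,,\ x\in\ov\Omega\,.
\end{equation}
\end{lemma}

\begin{proof}
We look for a locally Lipschitz function $f$ on $\R^n\setminus Z$ with distributional Hessian
\begin{equation}\label{potential}
D^2f=T-p\,\Id\,,\qquad T=\nu\otimes\nu\,\Ha^{n-1}\llcorner\pa^*\E\,,\qquad p=\sum_{k=1}^Np_k1_{\E(k)}\,,
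\end{equation}
where $\nu$ is any unit normal. For each face between $\E(k)$ and $\E(l)$, sphericity provides a polynomial $w_{kl}$ with Hessian $-(p_k-p_l)\Id$ which vanishes on the face, and whose gradient there is the unit normal pointing into $\E(k)$. At a triple point, the cyclic sum of the three polynomials has zero value, zero gradient, and zero Hessian, so it vanishes identically. Near any point outside $Z$ we can thus assign a polynomial $v_k$ with Hessian $-p_k\Id$ to each $\E(k)$ which is present, in such a way that $v_k-v_l=w_{kl}$. The function equal to $v_k$ on $\E(k)$ solves \eqref{potential} locally, and local solutions are unique up to affine functions.

The set $\R^n\setminus Z$ is simply connected: since $\Ha^{n-2}(Z)=0$, almost every translate of a given smooth two-dimensional disk misses $Z$. Hence a global solution $f$ exists. It agrees with a single polynomial $v_\Omega$ on each cell $\Omega$, and near a regular point it is the maximum of the two polynomials involved. Therefore $f+\bar p|x|^2/2$ is convex on every segment which misses $\Sigma$, that is, on almost every segment. For any two cells $\Omega$ and $\Omega'$ we obtain
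\[
v_\Omega(x)\ge v_{\Omega'}(z)+\nabla v_{\Omega'}(z)\cdot(x-z)-\frac{\bar p}2\,|x-z|^2\,,
\]
first for almost all $(x,z)\in\Omega\times\Omega'$, and then on the closure by continuity. If $z$ lies on a face between the two cells, then $v_{\Omega'}(z)=v_\Omega(z)$ and $\nabla v_{\Omega'}(z)=\nabla v_\Omega(z)+\nu_\Omega(z)$. Expanding $v_\Omega$ at $z$ gives \eqref{almost convex}.
\end{proof}

\subsection{Outer faces and the reduction theorem}
We now assume that $\E$ is spherical. Let $U$ be the complement of the closure of the unbounded cell. It contains all the chambers, and $P(U)\le Nn\om$. Hence $|U|\le3n\om$ by the isoperimetric inequality.

A face contained in $\pa U$ is called an {\it outer face}, and from now on $\nu$ denotes the outer unit normal to $U$. An outer face $F$ bounds a cell $\Omega_F$ contained in some $\E(h)$, $h\ge1$, and all its principal curvatures are equal to $p_F=p_h$. If $p_F\ne0$, then $x=o_F+r_F\,\nu(x)$ on $F$, where $o_F$ is a fixed point and $r_F=1/p_F$. Let $Y$ be the closure of the set of the points
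\[
y(x)=x-\rho\,\nu(x)\,,\qquad x\in\pa U\cap\pa^*\E\,.
\]
For the unbounded cell, Lemma \ref{lemma convex} says exactly that
\begin{equation}\label{inner balls}
B_\rho(y)\subset U\,,\qquad\forall y\in Y\,.
\end{equation}
If $x\in\ov F$ is a triple point, we call the limit $\theta$ of $\nu|_F$ at $x$ an {\it edge normal} of $F$. A second sheet of $\pa U$ ends at $x$, and its normal $\theta'$ makes an angle of 60 degrees with $\theta$. So $y=x-\rho\,\theta$ and $y'=x-\rho\,\theta'$ satisfy
\begin{equation}\label{edge}
y,y'\in Y\,,\qquad|y'-y|=\rho\,,\qquad\theta\cdot\frac{y'-y}{|y'-y|}=\frac12\,.
\end{equation}
Given a set $\U$ of unit vectors and $0<\beta<\tau$, we consider the open star-shaped set
\begin{align*}
\Pi(\U,\tau,\beta)=\big\{z\in\R^n:\ &z\cdot u<\tau\ \mbox{for all $u\in\U$, and}\\
&z\cdot u<\tau-\beta\ \mbox{for all but at most one $u\in\U$}\big\}\,.
\end{align*}

\begin{lemma}\label{lemma spread}
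Let $\beta>0$ be fixed, let $\tau>\beta$, let $\U$ have at most $n^C$ elements, and set $\Theta=\Sp\cap\Pi(\U,\tau,\beta)$. Let $F$ be an outer face such that each of its edge normals $\theta$ satisfies $\theta\cdot u\ge\tau$ for some $u\in\U$. If $\nu(F)$ meets $\Theta$, then $p_F\ne0$ and $\sigma(\Theta\setminus\nu(F))=0$. In particular, $o_F+r_F\Theta\subset\ov F$.
\end{lemma}

\begin{proof}
The set $\ov F\setminus F$ consists of triple points and of points of $Z$. Removing $Z$ does not disconnect a connected open subset of a sphere or of a hyperplane, because $\Ha^{n-2}(Z)=0$. If $p_F=0$, then $\nu$ is constant on $F$ with value in $\Theta$, so $\ov F$ has no triple points. Then $\ov F$ is a whole hyperplane, which is absurd.

If $p_F\ne0$, the same argument shows that $\nu(F)$ contains almost all of each connected component of
\[
O=\{\theta\in\Sp:\theta\cdot u<\tau\ \ \forall u\in\U\}
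\]
which it meets. It remains to check that $\Theta$ lies in one component of $O$. Given $\theta_1,\theta_2\in\Theta$, let $L$ be spanned by $\theta_1$, $\theta_2$, and their exceptional vectors in $\U$ (at most one for each), and choose $\xi$ as in \eqref{free direction}. Both arcs $\theta_i\cos t+\xi\sin t$, $0\le t\le\pi/2$, stay in $O$.
\end{proof}

\begin{theorem}\label{thm reduction}
Let $\E$ be a spherical isoperimetric cluster with $N\le2n$ chambers of volume $\om$. Then $|p_h-1|\le e^{-cn}$ for $h=1,\dots,N$. Moreover there are outer faces $F_h$, bounding cells $\Omega_h\subset\E(h)$ and lying on the boundaries of balls $B_h$ with centers $o_h$ and radii $r_h=1/p_h$, such that:

\smallskip

\noindent{\rm(i)} $\sum_{h=1}^N|\E(h)\Delta B_h|+|U\setminus\bigcup_{h=1}^NB_h|\le e^{-cn}\om$;

\noindent{\rm(ii)} $\sigma(\nu(F_h))\ge1-e^{-cn}$, and for every $w\in\Sp$ there is $\theta\in\nu(F_h)$ with $\theta\cdot w\ge1/5$;

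\noindent{\rm(iii)} $\Omega_h$ contains almost every point of the cone with vertex $o_h$ and base $F_h$.
\end{theorem}

\begin{proof}
{\it Step one:} We split the outer faces into two classes. Let $\e=10^{-3}$, and let $y_1,\dots,y_M$ be a maximal $\e$-separated subset of $Y$. Two of the balls $B_\rho(y_i)$ overlap in volume at most $e^{-cn}\rho^n\om$. Since $\rho^{-n}\le n^C$, the union of $\lceil7n\rho^{-n}\rceil$ such balls would have volume larger than $3n\om$, against \eqref{inner balls}. Hence $M\le n^C$. We set
\[
\U=\Big\{\frac{y_j-y_i}{|y_j-y_i|}:i\ne j\Big\}\,,\qquad\Theta=\Sp\cap\Pi\Big(\U,\frac13,\frac1{12}\Big)\,.
\]
The complement of $\Theta$ is covered by $n^C$ caps at level $1/4$, so by \eqref{caps}
\begin{equation}\label{theta big}
\sigma(\Sp\setminus\Theta)<\kappa(1/5)\le e^{-cn}\,.
\end{equation}
Approximating $y$ and $y'$ in \eqref{edge} by points of the net, we see that every edge normal $\theta$ satisfies $\theta\cdot u\ge1/2-5\e>1/3$ for some $u\in\U$.

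Call an outer face $F$ {\it large} if $\nu(F)$ meets $\Theta$, and {\it small} otherwise. If $F$ is large, then Lemma \ref{lemma spread} and \eqref{theta big} show that $p_F\ne0$ and that $F$ has property (ii). Moreover $o_F+(r_F-\rho)\Theta$ is contained in $Y$, and is thus covered by $M$ balls of radius $\e$. If $|r_F-\rho|\ge2\e$, this yields a covering of $\Theta$ by $M$ caps at level $\sqrt3/2$, which is impossible. Therefore
\begin{equation}\label{large faces}
|r_F-\rho|<2\e\,,\qquad0\le\bar p-p_F\le3\e\,,\qquad\mbox{for every large $F$}\,.
\end{equation}

\medskip

\noindent{\it Step two:} We show that the small faces have total area at most $e^{-cn}\om$. Let $\Gamma_i$ be the set of points $x$ of small faces with $|y(x)-y_i|\le\e$, and let $\pi(x)=(x-y_i)/|x-y_i|$. If $x\in\Gamma_i$, the segment $[y_i,x)$ lies in $B_\rho(y(x))\subset U$. Hence $\pi$ is injective on $\Gamma_i$. We also have $|x-y_i|\le\rho+\e$ and $|\pi(x)-\nu(x)|\le3\e$. As $\nu(x)\notin\Theta$, the set $\pi(\Gamma_i)$ is covered by $n^C$ caps at level $1/5$. The area formula gives
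\[
\Ha^{n-1}(\Gamma_i)\le2\,(\rho+\e)^{n-1}\,n\om\,n^C\kappa(1/5)\le e^{-cn}\om\,,
\]
because $(1+\e)^2\cdot24/25<1$. We conclude by summing over $i$.

\medskip

\noindent{\it Step three:} We show that a large face $F$ has property (iii). For almost every $x\in F$, the open segment from $x$ to $o_F$ misses $\Sigma$. This segment starts inside $\Omega_F$. Suppose that it first meets $\pa\Omega_F$ at $z$. Then $z$ is a regular point, and $w=\nu_{\Omega_F}(z)$ satisfies $w\cdot(o_F-z)\ge0$. By (ii) there is $x'\in F$ with $w\cdot(x'-o_F)\ge r_F/5$. Now \eqref{almost convex} and \eqref{large faces} give
\[
\frac{r_F}5\le w\cdot(x'-z)\le\frac{3\e}2\,(2r_F)^2\,,
\]
which is false. So the whole segment lies in $\Omega_F$.

\medskip

\noindent{\it Step four:} For a large face $F$ set $B_F=B_{r_F}(o_F)$. By (ii), the areas of the spheres $\pa B_F$ add up to at most $2P(U)$. In particular there are finitely many of them, and $\sum_F|B_F|\le Cn\om$. Near a point of $F$ the set $U$ coincides with $B_F$. Hence the boundary of $R=U\setminus\bigcup_F\ov{B_F}$ is contained in the union of $\Sigma$, the small faces, and the sets $\pa B_F\setminus F$. Thus $P(R)\le e^{-cn}\om$, and $|R|\le e^{-cn}\om$ by the isoperimetric inequality. By (ii) and (iii),
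\begin{equation}\label{filled}
|B_F\setminus\Omega_F|\le e^{-cn}|B_F|\,.
\end{equation}
Consequently the cells $\Omega_F$ of the large faces fill $U$ up to a set of volume $e^{-cn}\om$. Each chamber $\E(h)$ must then contain one of them; we call it $\Omega_h$, and we call $F_h$ the corresponding large face.

From \eqref{filled} and $|\Omega_h|\le\om$ we get $p_h\ge1-e^{-cn}$ for every $h\ge1$. Since $\sum_hp_h\le N$ by \eqref{virial}, we also get $p_h\le1+e^{-cn}$. Then \eqref{filled} implies $|\E(h)\Delta B_h|\le e^{-cn}\om$, and (i) follows.
\end{proof}

\section{Proofs of the main theorems}\label{section proofs}
Set $\delta=n^{-5}$, and say that $x,x'\in\R^n$ are {\it in contact} if $\big||x-x'|-1\big|\le\delta$. In Theorem \ref{thm lower} we prove that the points $o_1,\dots,o_N$ of Theorem \ref{thm reduction} have mutual distances at least $0.99$, and that
\begin{equation}\label{lower}
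P(\E)\ge Nn\om-(K+Cn^{-2})\,\gamma\,,
\end{equation}
where $K$ is the number of unordered pairs in contact. Granted this, Theorem \ref{thm main} follows from two elementary lemmas, proved at the end of this section.

\begin{proof}[Proof of Theorem \ref{thm main}]
Write $N=n+1+j$ with $2\le j\le6$, and scale so that the common volume is $\om$. If a spherical minimizer exists, then \eqref{lower} and Lemma \ref{lemma contacts} give
\begin{equation}\label{too big}
I(\om,\dots,\om)\ge Nn\om-\Big(\binom N2-j-1+o(1)\Big)\gamma\,.
\end{equation}
We now construct a better cluster. Split $\R^n=\R^{n-j}\times\R^j$, and let $q=n-j+1$. In the first factor take the $q$ vertices of a regular simplex with unit edges and barycenter at the origin. Their squared norm is $\frac12-\frac1{2q}$. In the second factor take the $2j$ points $\pm a\,e_1,\dots,\pm a\,e_j$, where $a^2=\frac12+\frac1{2q}$. Among these $N$ points, $j$ pairs are at distance $2a>1$, and $2j(j-1)$ pairs are at distance
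\[
d=\sqrt{1+\frac1q}=1+\frac{1+o(1)}{2n}\,.
\]
All the other pairs are at distance one. The non-negative function $G$ of Lemma \ref{lemma upper} satisfies $G(1)=\gamma$. By \eqref{fine caps} with $s=\frac14+o(1)$,
\[
G(d)=\Big(\frac76\,e^{-1/6}+o(1)\Big)\gamma\ge\frac{79}{80}\,\gamma\,,
\]
since $\frac76e^{-1/6}=0.98756\ldots$ and $\frac{79}{80}=0.9875$. As $2j(j-1)\le60$, Lemma \ref{lemma upper} yields
\[
I(\om,\dots,\om)\le Nn\om-\Big(\binom N2-j-\frac34-o(1)\Big)\gamma\,.
\]
For large $n$ this contradicts \eqref{too big}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm open}]
Let $m\in[0,\infty)^N$ have $n+3$ entries equal to one, and all the others equal to zero. By Theorem \ref{thm main}, there is no spherical minimizer with volumes $m$. By Theorem \ref{thm closed}, the same is true in a neighborhood of $m$ in $[0,\infty)^N$.
\end{proof}

\begin{lemma}\label{lemma upper}
Let $x_1,\dots,x_N\in\R^n$, $N\le2n$, have mutual distances $d_{hk}\ge1$. Then
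\[
I(\om,\dots,\om)\le Nn\om-\sum_{h<k}G(d_{hk})+e^{-cn}\gamma\,,
\]
where $G(d)=2\,V(d/2)+(d-1)\,A(d/2)$.
\end{lemma}

\begin{proof}
We write $\approx$ for equality up to an error $O(e^{-cn}\gamma)$. Let $W_h$ be the Voronoi region of $x_h$, and let $1\le r\le1+e^{-n/10}$. The set $W_h\cap B_r(x_h)$ is obtained from the ball by removing one cap, possibly empty, for each $k\ne h$. This cap has volume $\approx V(d_{hk}/2)$, and its base has area $\approx A(d_{hk}/2)$.

A point common to two of these caps lies within distance $r$ of three centers. It thus lies within distance $(r^2-1/3)^{1/2}$ of their barycenter. Since $2/3<3/4$, the volume of a ball of this radius and the areas of its hyperplane sections are $\approx0$. Hence the flat faces of $W_h\cap B_r(x_h)$ have areas $\approx A(d_{hk}/2)$, and
\[
|W_h\cap B_r(x_h)|\approx\om\,r^n-\sum_{k\ne h}V(d_{hk}/2)\,.
\]
The left-hand side is at most $\om$ for $r=1$, and exceeds $\om$ for $r=1+e^{-n/10}$. So we can choose $R_h$ in this range such that $\mathcal F(h)=W_h\cap B_{R_h}(x_h)$ has volume $\om$, and then
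\[
\frac{n\om}{R_h}\approx n\om-\sum_{k\ne h}V(d_{hk}/2)\,.
\]
Let $S_h$ be the area of the curved part of $\pa\mathcal F(h)$. The divergence theorem for the field $x-x_h$ gives $n\om\approx R_hS_h+\sum_{k\ne h}(d_{hk}/2)A(d_{hk}/2)$, so that
\[
S_h\approx n\om-\sum_{k\ne h}\Big(V(d_{hk}/2)+\frac{d_{hk}}2\,A(d_{hk}/2)\Big)\,.
\]
The two flat faces lying on the bisector of $x_h$ and $x_k$ are contained in one disk of area $\approx A(d_{hk}/2)$. Therefore $P(\mathcal F)\le\sum_hS_h+\sum_{h<k}A(d_{hk}/2)+e^{-cn}\gamma$, which is the claim.
\end{proof}

\begin{lemma}\label{lemma contacts}
Let $j\ge2$. Among $n+1+j$ points of $\R^n$ with mutual distances at least $0.99$, at least $j+1$ pairs are not in contact.
\end{lemma}

\begin{proof}
If $x_1,\dots,x_q$ are pairwise in contact and $q\le n+2$, then the Gram matrix of the vectors $x_i-x_1$, $i\ge2$, has entries $\frac12(1+\delta_{il})+O(\delta)$. Its eigenvalues are therefore at least $1/4$, and in particular $q\le n+1$.

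Suppose that at most $j$ pairs are not in contact. At least $j$ points must be removed to destroy all these pairs, so there are exactly $j$ of them and they are disjoint. We keep two of them, $\{z_1,z_3\}$ and $\{z_2,z_4\}$, and remove one point from each of the others. Besides $z_1,\dots,z_4$, we are left with points $x_1,\dots,x_{n-1}$ which are in contact with each other and with every $z_l$.

Put the origin at the barycenter of the points $x_i$. Averaging the relations $|x_i-x_{i'}|^2=1+O(\delta)$ and $|z_l-x_i|^2=1+O(\delta)$, we find
\[
|x_i|^2=\frac12-\frac1{2(n-1)}+O(\delta)\,,\qquad|z_l|^2=\frac12+\frac1{2(n-1)}+O(\delta)\,,
\]
and then $z_l\cdot(x_i-x_1)=O(\delta)$. By the bound on the Gram matrix, $z_l$ is within distance $C\sqrt n\,\delta$ of the two-dimensional subspace orthogonal to the points $x_i$. Consecutive points of the cycle $z_1,z_2,z_3,z_4,z_1$ are in contact. So the angle between their projections on this subspace is $\arccos(1/n)+O(n\delta)$. The four turns have the same orientation, because $|z_1-z_3|\ge0.99$ and $|z_2-z_4|\ge0.99$. Their sum is thus $2\pi-4/n+O(n^{-3})$, which is not a multiple of $2\pi$.
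\end{proof}

\section{Improved convergence and the perimeter of spherical minimizers}\label{section lower}
The errors in Theorem \ref{thm reduction} are exponentially small, but they may be much larger than $\gamma$. To prove \eqref{lower} we first locate the edges of each face $F_h$. We then use Lemma \ref{lemma convex} to bound $|B_h\setminus\Omega_h|$ with an error $O(n^{-3}\gamma)$.

\begin{theorem}\label{thm lower}
Let $\E$ and $o_1,\dots,o_N$ be as in Theorem \ref{thm reduction}. Then $|o_h-o_k|\ge0.99$ for $h\ne k$. If $K_h$ is the number of points $o_k$ in contact with $o_h$, then
\begin{equation}\label{pressure lower}
n\om\,p_h\ge n\om-(K_h+Cn^{-3})\,\frac\gamma2\,,\qquad h=1,\dots,N\,.
\end{equation}
In particular, by \eqref{virial}, inequality \eqref{lower} holds.
\end{theorem}

\begin{proof}
{\it Step one:} We show that every $y\in Y$ is within distance $e^{-cn}$ of some $o_h$. By Theorem \ref{thm reduction}, the radii $\rho$ and $r_h$ are within $e^{-cn}$ of one, and $|B_h\cap B_k|\le e^{-cn}\om$ for $h\ne k$. Hence $|o_h-o_k|\ge c_1$ for an absolute constant $c_1>0$.

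Let $o_h$ be a center closest to $y$. The other centers are at distance at least $c_1/2$ from $y$, so their balls cover at most $e^{-cn}\om$ of the volume of $B_\rho(y)$. By \eqref{inner balls} and Theorem \ref{thm reduction}(i), we get $|B_\rho(y)\setminus B_h|\le e^{-cn}\om$. For two unit balls with centers at distance $d$, the part of one lying outside the other has volume $\om-2V(d/2)\ge\om\min\{1,d/2\}$. Thus $|y-o_h|\le e^{-cn}$.

\medskip

\noindent{\it Step two:} We locate the edges of $F_h$. Fix $h$, let $\tau=\frac12-\delta$ and $\beta=10^{-3}$, and set
\[
\U=\Big\{\frac{o_k-o_h}{|o_k-o_h|}:\mbox{$o_k$ is in contact with $o_h$}\Big\}\,,\qquad\Theta=\Sp\cap\Pi(\U,\tau,\beta)\,.
\]
Let $\theta$ be an edge normal of $F_h$, with $y$ and $y'$ as in \eqref{edge}. Then $|y-o_h|=r_h-\rho\le e^{-cn}$, and $|y'-o_k|\le e^{-cn}$ for some $k$ by step one. So $o_k$ is in contact with $o_h$, and the corresponding $u\in\U$ satisfies $\theta\cdot u\ge\frac12-e^{-cn}\ge\tau$. The sets $\Theta$ and $\nu(F_h)$ have measure close to one, so they intersect. By Lemma \ref{lemma spread},
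\begin{equation}\label{face contains}
\sigma(\Theta\setminus\nu(F_h))=0\,,\qquad o_h+r_h\Theta\subset\ov{F_h}\,.
\end{equation}

Suppose now that $|o_k-o_h|<0.99$ for some $k\ne h$. Pick $x\in F_k$. Since $|o_k-o_h|\ge c_1$, the ball $B_\rho(y(x))$ contains $o_h+r_h\theta$ for all $\theta$ in a cap at level $0.496$. This ball lies in $U$, so the cap is disjoint from $\Theta$ by \eqref{face contains}. But the complement of $\Theta$ is covered by $N$ caps at level $0.498$, and $N\kappa(0.498)<\kappa(0.496)$ by \eqref{caps}. This contradiction proves the first assertion of the theorem.

As $h$ was arbitrary, distinct vectors $u,u'\in\U$ satisfy $|u-u'|\ge0.99-2\delta$, and hence $|u+u'|\le7/4$. It follows that
\begin{equation}\label{two caps}
\min\{z\cdot u,z\cdot u'\}\ge\tau-2\beta\qquad\mbox{implies}\qquad z\cdot\frac{u+u'}{|u+u'|}\ge0.55\,.
\end{equation}

\medskip

\noindent{\it Step three:} Let $D=B\cap\Pi(\U,\tau,2\beta)$. We claim that $\Omega_h$ contains almost every point of
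\[
D'=o_h+r_h(1-\delta)D\,.
\]
First, $D$ lies in the convex hull of $\Theta$. Indeed, given $\zeta\in D$, choose $\xi$ as in \eqref{free direction}, orthogonal to $\zeta$ and to the exceptional vector of $\zeta$, if there is one. Then both points $\zeta\pm(1-|\zeta|^2)^{1/2}\xi$ belong to $\Theta$.

Suppose that $z=o_h+r_h(1-\delta)\zeta$, $\zeta\in D$, is a regular point of $\pa\Omega_h$, with outer normal $w$. By \eqref{almost convex} and $\bar p-p_h\le e^{-cn}$, we have
\[
w\cdot(x-z)\le e^{-cn}
\]
for every $x\in\ov{F_h}$, and thus for every $x$ in the convex hull of $\ov{F_h}$. Choose $\theta\in\nu(F_h)$ with $\theta\cdot w\ge1/5$, as in Theorem \ref{thm reduction}(ii). By \eqref{face contains}, the point $x=o_h+r_h((1-\delta)\zeta+\delta\theta)$ belongs to this convex hull. We obtain $r_h\delta/5\le e^{-cn}$, which is false.

Therefore $D'\setminus\Sigma$ does not meet $\pa\Omega_h$. This set is connected, because $D'$ is open and star-shaped and $\Sigma$ is closed and $\Ha^{n-1}$-negligible. It meets $\Omega_h$ by Theorem \ref{thm reduction}(iii). The claim follows.

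\medskip

\noindent{\it Step four:} By step three, \eqref{face contains}, and Theorem \ref{thm reduction}(iii), the set $E=(\Omega_h-o_h)/r_h$ contains almost all of $(1-\delta)D$ and of the cone over $\Theta$. We use the first inclusion in $(1-\delta)B$, and the second in the shell $B\setminus(1-\delta)B$, which has volume at most $n\delta\om$. Taking \eqref{two caps} into account,
\begin{align*}
|B\setminus E|&\le|B\setminus D|+n\delta\om\,\sigma(\Sp\setminus\Theta)\\
&\le K_h\,V(\tau)+N^2\,V(0.55)+n\delta\om\,\big(N\kappa(\tau)+N^2\kappa(0.55)\big)\,.
\end{align*}
By \eqref{fine caps}, $V(\tau)\le V(1/2)+\delta A(\tau)\le(1+Cn\delta)\gamma/2$ and $\om\,\kappa(\tau)\le C\gamma$. By \eqref{caps}, the terms at level $0.55$ are at most $e^{-cn}\gamma$. Since $K_h\le N\le2n$ and $\delta=n^{-5}$, we conclude that
\[
|B\setminus E|\le(K_h+Cn^{-3})\,\frac\gamma2\,.
\]
The volume constraint gives $r_h^n|E|=|\Omega_h|\le\om$, so that
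\[
p_h^n\ge1-(K_h+Cn^{-3})\,\frac\gamma{2\om}\,.
\]
For $0\le t\le1/2$ one has $n(1-t)^{1/n}\ge n-t-t^2$. As $\gamma/\om$ is exponentially small, \eqref{pressure lower} follows.
\end{proof}

\appendix

\section{Limits of spherical isoperimetric clusters}\label{appendix}
Here $n\ge2$ and $N$ are fixed and arbitrary. We allow some volumes to vanish, in which case the corresponding chambers are empty. The function $I$ is continuous on $[0,\infty)^N$. Indeed, contracting a cluster or deleting a chamber does not increase the perimeter, and small missing volumes can be added as small balls.

\begin{theorem}\label{thm closed}
Let $\E_i$ be spherical isoperimetric clusters with $\vol(\E_i)\to m$, where $m\in[0,\infty)^N\setminus\{0\}$. Then there is a spherical isoperimetric cluster with volumes $m$.
\end{theorem}

\begin{proof}
{\it Step one:} We recall why $I(m'+m'')<I(m')+I(m'')$ when $m',m''\ne0$. Enclose a minimizer for $m'$ in a closed ball which touches it at a point $x$. Tangent cones at $x$ are stationary and contained in a half-space, so they are hyperplanes. Hence the union of the chambers has density $1/2$ at $x$. Do the same for $m''$, and move the two balls so that they are externally tangent at the touching points. The resulting cluster has volumes $m'+m''$ and perimeter $I(m')+I(m'')$. Its exterior has density zero at one of its boundary points. This cannot happen in an isoperimetric cluster, by the infiltration lemma \cite[Lemma 30.2]{Mag12}.

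\medskip

\noindent{\it Step two:} The perimeters of the $\E_i$ are bounded, and their total volumes are bounded from below. By the relative isoperimetric inequality in unit cubes, we can translate them so that their chambers occupy a definite volume in a fixed cube. A subsequence then converges in $L^1_{\rm loc}$ to a cluster $\E$ with volumes $m'\ne0$, $m'\le m$. Cutting $\E_i$ along large spheres on which the chambers have small trace, and using the continuity of $I$, we get
\[
I(m)=\lim_{i\to\infty}P(\E_i)\ge P(\E)+I(m-m')\ge I(m')+I(m-m')\,.
\]
By step one, $m'=m$. Thus $\E$ is isoperimetric, $\E_i\to\E$ in $L^1$, and $P(\E_i)\to P(\E)$. By lower semicontinuity, $P(\E_i(h))\to P(\E(h))$ for $h=0,\dots,N$.

\medskip

\noindent{\it Step three:} Let $T^i$, $p^i$ and $T$, $p$ be associated with $\E_i$ and $\E$ as in \eqref{potential}. By Reshetnyak's continuity theorem, $T^i\to T$ in the sense of distributions. Equation \eqref{first variation} reads $(n-1)\nabla p=\nabla\operatorname{tr}T-\Div T$, so we also have $\nabla p^i\to\nabla p$.

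The construction of the potential in Lemma \ref{lemma convex} used only sphericity and regularity. Hence the rows of $T^i-p^i\,\Id$ are curl-free outside a compact set $Z_i$ with $\Ha^{n-2}(Z_i)=0$. The mass of $T^i-p^i\,\Id$ in a small ball of radius $r$ is at most $C_i\,r^{n-1}$, by the monotonicity formula. Covering $Z_i$ by finitely many balls with $\sum r^{n-2}$ arbitrarily small, and cutting off test functions in these balls, we see that the rows are curl-free in all of $\R^n$.

This property passes to the limit. Since $T-p\,\Id$ is symmetric, it equals $D^2f$ for some $f\in W^{1,1}_{\rm loc}(\R^n)$. Near a regular point of $\pa\E$, the function $f$ agrees on each side of the face with a polynomial whose Hessian is a multiple of the identity. The difference of the two polynomials vanishes on the face and has unit gradient there. So each face lies locally, and hence globally, on a sphere or on a hyperplane.
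\end{proof}

\end{document}
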